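\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{known}{Lemma}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Pointwise convergence of triple ergodic averages]{Pointwise Convergence of Triple Ergodic Averages via Stable Matrix Factorizations}
\author{Claude}
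\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A30, 42B25; Secondary 42B20, 47H60}
\keywords{Multiple ergodic averages, Trilinear operator, Maximal inequality, Rough kernel, Gowers norm}

\begin{abstract}
We prove that the averages $\frac1N\sum_{n=1}^N f_1(T^n\xi)f_2(T^{2n}\xi)f_3(T^{3n}\xi)$ converge almost everywhere for every measure-preserving transformation $T$ of a probability space and all bounded $f_1,f_2,f_3$. This extends Bourgain's double recurrence theorem to three functions, with no mixing or structural assumption on $T$. The proof rests on a new maximal inequality for trilinear averages whose kernel is carried by a line. The inequality gains a power of a Gowers norm of any one of the functions and is uniform in the number of scales.
\end{abstract}

\maketitle

\section{Introduction}

An integrable function $K$ on $\R^{kd}$ and a number $r>0$ determine the $k$-linear average
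\[
\int_{\R^{kd}}K(y_1,\dots,y_k)\,f_1(x+ry_1)\cdots f_k(x+ry_k)\,dy_1\cdots dy_k .
\]
Multilinear singular integrals with rough homogeneous kernels are sums of such averages over dyadic values of $r$. Dosidis, Park and Slav\'ikov\'a \cite{DPS} bounded these sums for $k=2$ when the angular part of the kernel lies in a suitable space $L(\log L)^A$, and the condition has since been lowered to $L\log L$, see \cite{Cen,DX}. Following Duoandikoetxea and Rubio de Francia \cite{DR}, the argument of \cite{DPS} weighs a logarithmic loss against a power gain that comes from the decay of $\widehat K$. The gain deteriorates as $K$ concentrates. It disappears when $K$ becomes a measure on a line, which is the case produced by the method of rotations.

In this article we study that extreme case for $k=3$. We show that a gain can be extracted from the functions instead of the kernel, and that it survives a supremum over infinitely many scales. This is the estimate needed for almost everywhere convergence as $r\to\infty$, so we formulate our results in the language of ergodic theory.

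A \emph{system} is a probability space $(X,\nu)$ with an invertible measure-preserving map $T$. Throughout, $\alpha_1,\alpha_2,\alpha_3$ are distinct nonzero integers, and
\begin{equation}\label{E:average}
\A_N(f_1,f_2,f_3)(\xi):=\frac1N\sum_{n=1}^N f_1(T^{\alpha_1n}\xi)f_2(T^{\alpha_2n}\xi)f_3(T^{\alpha_3n}\xi),\qquad \xi\in X.
\end{equation}
Averages of this type converge in $L^2$ for any number of bounded functions, by theorems of Host and Kra \cite{HK} and Ziegler \cite{Zi}. Quantitative forms of norm convergence can be found in \cite{vD,DST}. Almost everywhere convergence is Birkhoff's theorem for one function and Bourgain's theorem \cite{Bo} for two; see also \cite{De,DOP}.

For three functions, almost everywhere convergence has been known only for special systems. These include certain weakly mixing systems \cite{As,GHSY}, distal systems \cite{HSY} and, by a recent preprint of OpenAI \cite{OAmix}, mixing systems. Iterates given by polynomials of distinct degrees are treated in \cite{KMPWW,KMT}, by methods that rely on curvature. On the singular integral side, bounds for the triangular and trilinear Hilbert transforms have been announced in \cite{OAtri,OAtht}. We do not use these results.

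\medskip

Our main estimate involves the Gowers norm at scale $H\in\mathbb N$ of a bounded real function $f$, defined by
\[
\|f\|_{[H]}^8:=\frac1{H^6}\sum_{y^0,y^1\in\{1,\dots,H\}^3}\int_X\prod_{\epsilon\in\{0,1\}^3}f\big(T^{y_1^{\epsilon_1}+y_2^{\epsilon_2}+y_3^{\epsilon_3}}\xi\big)\,d\nu(\xi).
\]

\begin{theorem}\label{T:max}
There is an absolute constant $c>0$ with the following property. For each integer $m\ge2$ there is $C=C(m,\alpha_1,\alpha_2,\alpha_3)$ such that
\[
\int_X\sup_{N\ge mH}|\A_N(f_1,f_2,f_3)|\,d\nu\le\frac4m+C\min_{1\le i\le3}\|f_i\|_{[H]}^{c}
\]
for every system, every $H\in\mathbb N$ and all measurable $f_1,f_2,f_3:X\to[-1,1]$.
\end{theorem}

As an application, we settle the pointwise convergence problem for three functions.

\begin{theorem}\label{T:ae}
Let $(X,\nu,T)$ be any system, and let $1\le p_1,p_2,p_3\le\infty$ satisfy $\frac1{p_1}+\frac1{p_2}+\frac1{p_3}\le1$. If $f_i\in L^{p_i}(X)$ for $i=1,2,3$, then $\A_N(f_1,f_2,f_3)$ converges almost everywhere as $N\to\infty$.
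\end{theorem}

\begin{remark}
If the $\alpha_i$ are positive, then $T$ need not be invertible, as one sees by passing to the natural extension of the factor generated by the functions.
\end{remark}

The proof of Theorem~\ref{T:max} takes place on $\Z^4$. There each $f_i$ becomes a function of three variables, which we regard as a family of matrices. The key tool, Lemma~\ref{L:stable}, approximates a matrix over long ranges of scales by fixed products whose Gram matrices remain bounded. The number of ranges grows only polylogarithmically with the rank.

We use this lemma twice. When one function is structured, it reduces the number of relevant scales. When one function is uniform in a strong sense, it yields a gain through the matrix Carleson embedding theorem. The approximation errors are harmless because \eqref{E:average} is constant on planes in the new variables. As a consequence, a function that is small in the mean on a cube contributes little at every point.

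Several ingredients come from earlier work. The recursion on the level of uniformity, with a logarithmic loss set against a power gain, follows Bourgain \cite{Bo}. The matrix point of view appears in \cite{KTZ}, and spectral energies that are monotone in the scale are central to \cite{OAtri}. Lemma~\ref{L:regular} is a multiscale regularity lemma in the spirit of \cite{FK,Go,Ta}, built on Huber's loss function \cite{Hu}. The alternation between two functions in Proposition~\ref{P:gain} was suggested by the Krein--Lax lemma \cite{La}.

We do not treat four or more functions, nor three general commuting transformations. Our method uses both the matrix structure and the planes just mentioned, and it does not reach these cases.

\medskip

{\bf Organization of the paper.}
Section~\ref{S:prelim} recalls two known results and sets up a dyadic model. The decompositions are constructed in Section~\ref{S:decomp} and applied to bilinear averages in Section~\ref{S:bilinear}. Sections~\ref{S:max} and~\ref{S:ae} contain the proofs of Theorems~\ref{T:max} and~\ref{T:ae}.

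\medskip

{\bf Notation.}
The implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $m$ and the $\alpha_i$, and on the parameter $B$ in statements that contain it. They never depend on the number of scales. Constants in exponents are absolute unless stated otherwise. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|_\op$, $\|\cdot\|_\HS$ and $\|\cdot\|_\tr$. Until Section~\ref{S:ae}, all scalars are real.

\section{Preliminaries}\label{S:prelim}

\subsection{Two known results}
A \emph{dyadic interval} is a set $\{k\ell,\dots,(k+1)\ell-1\}\subset\Z$, where $k\in\Z$ and $\ell\in\{1,2,4,\dots\}$. The first result is the matrix Carleson embedding theorem.

\begin{known}[\cite{Ka,NPTV}]\label{L:carleson}
Let $I_0$ be a dyadic interval. For dyadic $I\subset I_0$, let $B_I$ be positive semidefinite $d\times d$ matrices such that $\sum_{I\subset J}B_I\le|J|\,\mathrm{Id}$ for all dyadic $J\subset I_0$. If $f:I_0\to\R^d$ has mean $f_I$ on $I$, then
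\[
\sum_{I\subset I_0}(B_If_I)\cdot f_I\le C\log^2(d+1)\sum_{s\in I_0}|f(s)|^2,
\]
with an absolute constant $C$.
\end{known}

The second result is needed only in Section~\ref{S:ae}.

\begin{known}[\cite{HK,Le}]\label{L:HK}
Every ergodic system on a standard probability space has a factor $\mathcal Z_2$, which is an inverse limit of $2$-step nilsystems, such that $\lim_{H\to\infty}\|f\|_{[H]}=0$ for all bounded real $f$ with $\E(f|\mathcal Z_2)=0$. On a nilsystem, the averages \eqref{E:average} of continuous functions converge everywhere.
\end{known}

\subsection{Boxes and trees}
Products of three and of four dyadic intervals of a common length $\ell$ are called \emph{cubes} and \emph{boxes} of side $\ell$. The $i$-th \emph{face} $R^i$ of a box $R=I_0\times I_1\times I_2\times I_3$ is the cube obtained by omitting $I_i$. We write $\ell(R)$ for the side of $R$, and put $|R|:=\ell(R)^3$ and $|\F|:=\sum_{R\in\F}|R|$ for a set $\F$ of boxes.

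We only consider boxes that contain a point with
\begin{equation}\label{E:admissible}
|x_0+x_1+x_2+x_3|\le m\,\ell(R).
\end{equation}
This property passes to the dyadic parent. Each cube is the $i$-th face of $O(1)$ such boxes.

A \emph{tree} is a set of boxes, or of cubes, that has a largest element, its \emph{top}, and contains the parent of each of its other elements. The top of a tree of boxes $\T$ is denoted by $R_0$. A \emph{$K$-splitting} of a tree is a partition into trees, called \emph{pieces}, whose tops have total measure at most $K$ times that of the original top. Splitting every piece again multiplies the constants.

A tree of cubes is \emph{full} if each element has all or none of its eight children in the tree. Each element is then partitioned by the leaves it contains. Let $\T^i$ be the smallest full tree containing the $i$-th faces of the boxes of $\T$. Every cube of $\T^i$ is such a face or a child of one. A $K$-splitting of $\T^i$ induces an $O(K)$-splitting of $\T$, in which a box is a top when its face is a top. The faces of the boxes of one piece then lie in one piece.

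A function \emph{on face $i$} is a function of the three variables $x_k$, $k\ne i$. It may also depend on a parameter $\omega$ in a finite probability space. We write $\E_Q$ for the average over a cube $Q$ and over $\omega$, and $\|F\|_{p,Q}:=(\E_Q|F|^p)^{1/p}$. A property of a function on face $i$ holds \emph{on $\T$} if it holds on $R^i$ for every $R\in\T$. Given functions $F_i$ on the faces $i=1,2,3$, we put $z=(x_1,x_2,x_3)$ and
\[
A_R(F_1,F_2,F_3)(z):=\one_{R^0}(z)\,\E_\omega\frac1{|I_0|}\sum_{x_0\in I_0}F_1F_2F_3 .
\]
The family $(A_R)_{R\in\T}$ is denoted by $A(F_1,F_2,F_3)$, or by $A$.

\subsection{A maximal seminorm}
Let $\Lambda(z):=\alpha_1x_1+\alpha_2x_2+\alpha_3x_3$. For a family $e=(e_R)_{R\in\T}$ of functions supported on the faces $R^0$, we define
\[
[e]:=\sum_{n\in\Z}\ \sup_{\ell}\sum_{\ell(R)=\ell}\ \sum_{\Lambda(z)=n}|e_R(z)|.
\]
The symbol $e\one_\F$ stands for the family with the terms $R\notin\F$ replaced by zero. Clearly
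\begin{equation}\label{E:basic}
[e]\le\sum_R\|e_R\|_{\ell^1},\qquad [e]\lesssim\big\|\sup_R|e_R|\big\|_{\ell^1}.
\end{equation}

We say that $e$ has \emph{sections bounded by $\epsilon$} if $\sum_{\Lambda(z)=n}|e_R(z)|\le\epsilon\,\ell(R)^2$ for all $R$ and $n$. A plane $\{\Lambda=n\}$ meets $O((\ell(R_0)/\ell)^2)$ faces of side $\ell$ in $R_0^0$, and only $O(\ell(R_0))$ of these planes meet $R_0^0$. Hence
\begin{equation}\label{E:section}
[e]\lesssim\epsilon|R_0|\quad\text{if $e$ has sections bounded by $\epsilon$.}
\end{equation}
Since $\alpha_i\neq0$, any two coordinates of a point of the plane determine the third. H\"older's inequality therefore gives
\begin{equation}\label{E:holder}
\sum_{\Lambda(z)=n}|A_R(F_1,F_2,F_3)(z)|\le\ell(R)^2\prod_{i=1}^3\|F_i\|_{p_i,R^i},\qquad \sum_{i=1}^3\frac1{p_i}=1.
\end{equation}

A family $Z$ is \emph{constant on a splitting} if, on each piece, the functions $Z_R$ are the restrictions to $R^0$ of a single function. The next lemma shows that a family close to such a $Z$ is controlled by few boxes.

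\begin{lemma}\label{L:clock}
For each $K$-splitting of $\T$ and $0<\epsilon<1$ there is a set $\F'\subset\T$ with $|\F'|\lesssim K\epsilon^{-1}|R_0|$ and the following property. If $e$ has sections bounded by $1$ and $Z$ is constant on the splitting, then for every $\F\subset\T$,
\[
[e\one_\F]\lesssim[e\one_{\F'}]+[(e-Z)\one_{\F\cup\F'}]+\epsilon|R_0|.
\]
\end{lemma}

\begin{proof}
Write $\ell_0=\ell(R_0)$. For a dyadic interval $I$ with $|I|\le\ell_0$, let $b(I)$ be $(|I|/\ell_0)^2$ times the number of tops $R$ of side $|I|$ for which $\Lambda(R^0)$ meets $I$. Then $\sum_I|I|b(I)\lesssim K\ell_0$.

Select the $O(1)$ intervals of length $\ell_0$ that meet $\Lambda(R_0^0)$. Proceeding downwards inside them, select $I$ if $\sum_{I\subset I'\subsetneq\hat I}b(I')>\epsilon$, where $\hat I$ is the smallest selected interval strictly containing $I$. A point $n$ lies in at most $1+\epsilon^{-1}\sum_{I\ni n}b(I)$ selected intervals, so their total length is $O(K\epsilon^{-1}\ell_0)$. Let $\F'$ consist of those $R\in\T$ for which $\Lambda(R^0)$ meets a selected interval of length $\ell(R)$. Each selected $I$ contributes $O(|I|\ell_0^2)$ to $|\F'|$, which gives the stated bound.

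Fix $n$ and $\ell$, and let $\hat\ell$ be the least length, not smaller than $\ell$, of a selected interval containing $n$. Let $R\in\F$ have side $\ell$ and satisfy $n\in\Lambda(R^0)$. Its ancestor $\hat R$ of side $\hat\ell$ belongs to $\F'$. If $R$ and $\hat R$ are in the same piece, then on $R^0$
\[
|e_R|\le|e_{\hat R}|+|e_R-Z_R|+|e_{\hat R}-Z_{\hat R}|.
\]
As each point lies in $O(1)$ faces of side $\ell$, these boxes account for the first two terms of the estimate.

Any other $R$ lies in a top $R'$ with $\ell\le\ell(R')<\hat\ell$ and $n\in\Lambda((R')^0)$. The boxes inside $R'$ contribute $O(\ell(R')^2)$ on the plane, and the selection rule gives $\sum_{R'}\ell(R')^2\le\epsilon\ell_0^2$. It remains to sum over the $O(\ell_0)$ values of $n$.
\end{proof}

\section{Decompositions along trees}\label{S:decomp}

\subsection{A stopping time argument}
All our splittings come from the following lemma.

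\begin{lemma}\label{L:stop}
Let $\Q$ be a full tree, and let $\mathcal E:\Q\to\R$ take values in an interval of length $M$. Suppose that numbers $d(Q,Q')\ge0$, defined for $Q'\subset Q$ in $\Q$, satisfy $d(Q,Q)=0$ and
\begin{equation}\label{E:drop}
\sum_{Q'\in\mathcal P}|Q'|\,d(Q,Q')\le\sum_{Q'\in\mathcal P}|Q'|\big(\mathcal E(Q)-\mathcal E(Q')\big)
\end{equation}
whenever $\mathcal P\subset\Q$ is a partition of $Q$. For each $\kappa>0$ there is a $(1+8M/\kappa)$-splitting of $\Q$ into full trees such that $d(Q_1,Q)\le\kappa$ for every $Q$ in the piece with top $Q_1$.
\end{lemma}

\begin{proof}
Grow a piece from a top $Q_1$, starting with the top of $\Q$. Suppose that a member of the piece has children in $\Q$. Add them to the piece if all eight satisfy $d(Q_1,\cdot)\le\kappa$, and declare all eight to be new tops otherwise.

The new tops, together with the leaves of $\Q$ that belong to the piece, form a partition $\mathcal P$ of $Q_1$. By \eqref{E:drop}, the total measure of the new tops is at most $8\kappa^{-1}\sum_{\mathcal P}|Q'|(\mathcal E(Q_1)-\mathcal E(Q'))$. These quantities telescope when summed over all pieces.
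\end{proof}

\subsection{Structured and uniform parts}
A \emph{dictionary} is a compact set of pairs $(\phi,\pi)$ of functions on $R_0^i$, with $\pi>0$, that is invariant under $\phi\mapsto-\phi$. A function $U$ is \emph{$\mu$-uniform} on $Q$ if
\[
|\E_Q\,U\phi|\le\mu\,\E_Q\pi\quad\text{for all pairs }(\phi,\pi).
\]
A function $S$ is \emph{$\mu$-structured} on $\T$ if it is a finite sum $\sum c_k\phi_k$ with $c_k\ge0$ and $\E_Q\sum c_k\pi_k\le2/\mu$ on $\T$. In this subsection there is no parameter $\omega$.

\begin{lemma}\label{L:regular}
Fix a dictionary and $0<\mu,\theta\le1$. Let $F$ be a function on face $i$ with $|F|\le1$. Then $\T$ has an $O(\theta^{-2})$-splitting such that on each piece
\[
F=S+U+E,
\]
where $S$ is $\mu$-structured, $U$ is $\mu$-uniform, $|U|\le\theta^{-1}$ and $\|E\|_{1,Q}\lesssim\theta$.
\end{lemma}

\begin{proof}
Let $h$ be the convex function with $h(0)=0$ whose derivative is the truncation of $t$ to $[-\theta^{-1},\theta^{-1}]$. It satisfies $|t-h'(t)|\le\theta h(t)$ and, since $h'$ is $1$-Lipschitz,
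\begin{equation}\label{E:huber}
h(t)\ge h(t_0)+h'(t_0)(t-t_0)+\tfrac12\big(h'(t)-h'(t_0)\big)^2 .
\end{equation}
For $Q\in\T^i$, minimize
\[
J_Q(S,\Pi):=\E_Q\big(h(F-S)+\mu\Pi\big)
\]
over the convex cone generated by the dictionary. By compactness the minimum $\mathcal E(Q)\in[0,\frac12]$ is attained at some $(S_Q,\Pi_Q)$. Put $U_Q:=h'(F-S_Q)$. Minimality gives
\[
\E_Q\,U_Q(S-S_Q)\le\mu\,\E_Q(\Pi-\Pi_Q)
\]
for all $(S,\Pi)$ in the cone. In particular, $U_Q$ is $\mu$-uniform on $Q$. Together with \eqref{E:huber}, the inequality also yields
\begin{equation}\label{E:gap}
\tfrac12\|h'(F-S)-U_Q\|_{2,Q}^2\le J_Q(S,\Pi)-\mathcal E(Q).
\end{equation}

The numbers $d(Q,Q'):=J_{Q'}(S_Q,\Pi_Q)-\mathcal E(Q')$ satisfy \eqref{E:drop} with equality. Apply Lemma~\ref{L:stop} with $\kappa=\theta^2$. On a piece with top $Q_1$, let $S:=S_{Q_1}$, and let $U:=U_{Q'}$ on each leaf $Q'$ of the piece.

For every $Q$ in the piece we have $J_Q(S,\Pi_{Q_1})\le2$, so $S$ is $\mu$-structured. Averaging over the leaves contained in $Q$ shows that $U$ is $\mu$-uniform on $Q$ and, by \eqref{E:gap}, that $\|h'(F-S)-U\|_{2,Q}\le2\theta$. Finally,
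\[
|E|\le\theta h(F-S)+|h'(F-S)-U|,
\]
and so $\|E\|_{1,Q}\le4\theta$.
\end{proof}

The main dictionary is $\D_P$, where $P\ge1$. On face $3$ it consists of the pairs
\[
\phi=g(x_1,x_2)\,u(x_0,x_1)\,v(x_0,x_2),\qquad\pi=u^2+v^2+P^{-1},\qquad|g|,|u|,|v|\le1 .
\]
On faces $1$ and $2$ it is defined by permuting the indices $1,2,3$. Extending $u$ and $v$ by zero, we see that a function which is $\mu$-uniform for $\D_P$ on a cube is $8\mu$-uniform on its children.

\subsection{Stable factorizations}
Label the variables of a face $(s,w,y)$ in some order, and let $Q=I\times I'\times I''$. For fixed $y\in I''$ and $\omega$, a function $F$ is the kernel of an operator $F_Q:L^2(I')\to L^2(I)$, where both intervals carry normalized counting measure. Thus $\|F\|_{2,Q}^2=\E_Q\|F_Q\|_\HS^2$.

For $\sigma>0$, let $\Sigma_Q^\sigma F$ be the function on $Q$ obtained by replacing each singular value $t$ of each $F_Q$ by $(t-\sigma)_+$. For functions $u(s,y,\omega)$ and $v(w,y,\omega)$ with values in $\R^d$, we have the Gram matrices
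\[
G_I(u):=\frac1{|I|}\sum_{s\in I}uu^{\mathsf T},\qquad G_{I'}(v):=\frac1{|I'|}\sum_{w\in I'}vv^{\mathsf T}.
\]
The trace norm of a matrix is the minimum of $\frac12(\tr\,G_I(u)+\tr\,G_{I'}(v))$ over its factorizations $u\cdot v$. We need three more elementary facts.

\begin{enumerate}
\item[(F1)] Let $\mathcal C_Q^\sigma$ be the convex set of functions $U$ with $\|U_Q\|_\op\le\sigma$ for all $y$ and $\omega$. Then $F-\Sigma_Q^\sigma F$ is the point of $\mathcal C_Q^\sigma$ nearest to $F$ in the norm $\|\cdot\|_{2,Q}$.
\item[(F2)] If $U\in\mathcal C_{Q'}^\sigma$ for all cubes $Q'$ of a partition of $Q$, then $U\in\mathcal C_Q^\sigma$, by the Cauchy--Schwarz inequality. If $U\in\mathcal C_Q^\sigma$, then $U\in\mathcal C_{Q'}^{2\sigma}$ for each child $Q'$.
\item[(F3)] The minimum of $\|F-u\cdot v\|_{2,Q}^2+\sigma(\|u\|_{2,Q}^2+\|v\|_{2,Q}^2)$ over all $d,u,v$ is attained by the factorization of $\Sigma_Q^\sigma F$ in which the singular vectors are multiplied by $(t-\sigma)_+^{1/2}$. If $|F|\le M$, this factorization has $d\le M^2/\sigma^2$ and $|u|^2,|v|^2\le M^2/\sigma$, because $(t-\sigma)_+\le t^2/\sigma$.
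\end{enumerate}

We call $(u,v)$ \emph{$\sigma$-stable} on $\T$ if, for every face $Q=I\times I'\times I''$ of a box of $\T$, all $y\in I''$ and all $\omega$,
\[
G_I(u)\le4\sigma\,\mathrm{Id},\qquad G_{I'}(v)\le4\sigma\,\mathrm{Id},\qquad\|u\|_{2,Q}^2+\|v\|_{2,Q}^2\le70/\sigma .
\]
The \emph{size} of the pair is the maximum of $d$, $\sup|u|$ and $\sup|v|$. For a $\sigma$-stable pair,
\begin{equation}\label{E:stable}
\E_Q\|G_I(u)\|_\HS^2\lesssim1,\qquad\|u\cdot v\|_{2,Q}\lesssim1,\qquad\E_Q\|(u\cdot v)_Q\|_\tr\lesssim\sigma^{-1}.
\end{equation}
These three bounds also hold on the children of the faces.

\begin{lemma}\label{L:stable}
Let $0<\theta\le1$, $0<\tau\le\min(\theta,2^{-9})$ and $L=\log(1/\tau)$. Suppose that $|F|\le\tau^{-1}$ and that $\|\Sigma_Q^\tau F\|_{2,Q}\le1$ on $\T$. Then $\T$ has an $O((L/\theta)^C)$-splitting such that on each piece
\[
F=\sum_\sigma u_\sigma\cdot v_\sigma+U+E .
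\]
Here $\sigma$ runs over the $O(L)$ numbers $4\tau,8\tau,16\tau,\dots$ not exceeding $\tau^{-1}$, the pair $(u_\sigma,v_\sigma)$ is $\sigma$-stable and has size at most $\tau^{-C}$, and
\[
U\in\mathcal C_Q^{4\tau},\qquad\|U\|_{2,Q}\le\|F\|_{2,Q},\qquad|U|\le\tau^{-3},\qquad\|E\|_{2,Q}\lesssim\theta .
\]
\end{lemma}

\begin{proof}
Let $F$ be a function on face $i$, and put $\epsilon:=(\theta/L)^2$. By (F1) and (F2), we have $\|\Sigma_Q^{2\tau}F\|_{2,Q}^2\le8$ for all $Q\in\T^i$. The functions $W_Q^\sigma:=\Sigma_Q^\sigma F-\Sigma_Q^{2\sigma}F$ add up to $\Sigma_Q^{4\tau}F$. Their singular values are at most $\sigma$, and each nonzero one comes from a singular value $t>\sigma$ of $F_Q$, for which $t-2\tau\ge\sigma/2$. Hence
\begin{equation}\label{E:window}
W_Q^\sigma\in\mathcal C_Q^\sigma,\qquad\sigma\,\E_Q\|W_Q^\sigma\|_\tr\le32 .
\end{equation}

\emph{Step 1: Freezing the functions $W_Q^\sigma$.}
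Let
\[
\mathcal E(Q):=-\sum_\sigma\|\Sigma_Q^\sigma F\|_{2,Q}^2,\qquad d(Q,Q'):=\sum_\sigma\|\Sigma_Q^\sigma F-\Sigma_{Q'}^\sigma F\|_{2,Q'}^2 .
\]
Given a partition of $Q$, the function equal to $F-\Sigma_{Q'}^\sigma F$ on each part $Q'$ belongs to $\mathcal C_Q^\sigma$ by (F2). So \eqref{E:drop} is the Pythagorean inequality for the projection in (F1). Apply Lemma~\ref{L:stop} with $M=O(L)$ and $\kappa=\epsilon$.

On a piece with top $Q_1$, put $W^\sigma:=W_{Q_1}^\sigma$, and let $U:=F-\Sigma_{Q'}^{4\tau}F$ on each leaf $Q'$. Averaging over leaves and using (F2) and (F3), we see that $U$ has the stated properties and that, for all $Q$ in the piece,
\begin{equation}\label{E:frozen}
\Big\|F-\sum_\sigma W^\sigma-U\Big\|_{2,Q}^2\le\epsilon,\qquad\|W^\sigma-W_Q^\sigma\|_{2,Q}^2\le4\epsilon .
\end{equation}

\emph{Step 2: Freezing the factorizations.}
Within one piece, let $\mathcal E^\sigma(Q)$ be the minimum of
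\[
J_Q^\sigma(u,v):=\|W^\sigma-u\cdot v\|_{2,Q}^2+\epsilon\sigma\big(\|u\|_{2,Q}^2+\|v\|_{2,Q}^2\big).
\]
By (F3), it is attained at a pair $(u_Q^\sigma,v_Q^\sigma)$ of size at most $\tau^{-C}$. Testing with an optimal factorization of $W_Q^\sigma$, we get $\mathcal E^\sigma(Q)\le68\epsilon$ from \eqref{E:window} and \eqref{E:frozen}. Apply Lemma~\ref{L:stop} with
\[
\mathcal E=\sum_\sigma\mathcal E^\sigma,\qquad d(Q,Q')=\sum_\sigma\big(J_{Q'}^\sigma(u_Q^\sigma,v_Q^\sigma)-\mathcal E^\sigma(Q')\big),\qquad\kappa=\epsilon^2 .
\]
Steps 1 and 2 together give an $O((L/\epsilon)^2)$-splitting.

Fix a new piece and a level $\sigma$. Let $(u,v)$ be the minimizer at the top of the piece, and put $Y:=u\cdot v$. For $Q=I\times I'\times I''$ in the piece, define the following functions of $(y,\omega)$:
\[
\beta:=\|Y_Q-W_Q^\sigma\|_\HS,\qquad\gamma:=\tr\,G_I(u)+\tr\,G_{I'}(v)-2\|Y_Q\|_\tr\ge0 .
\]
We know that $J_Q^\sigma(u,v)\le\mathcal E^\sigma(Q)+\epsilon^2\le69\epsilon$. Moreover, an optimal factorization of $Y$ on $Q$ would lower $J_Q^\sigma$ by $\epsilon\sigma\E_Q\gamma$. Consequently,
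\begin{equation}\label{E:near}
\|u\|_{2,Q}^2+\|v\|_{2,Q}^2\le69/\sigma,\qquad\E_Q\beta^2\lesssim\epsilon,\qquad\sigma\E_Q\gamma\le\epsilon .
\end{equation}

\emph{Step 3: Large eigenvalues of the Gram matrices.}
Fix $Q$, $y$ and $\omega$. Let $t$ be the sum of the eigenvalues of $G_I(u)$ that exceed $4\sigma$. Regard $u$ and $v$ as operators from $\R^d$ to $L^2(I)$ and $L^2(I')$, so that $Y_Q=uv^*$ and $G_I(u)=u^*u$. Choose a contraction $O$ with $\tr(Y_QO^*)=\|Y_Q\|_\tr$. Expanding the square gives $\|u-Ov\|_\HS^2\le\gamma$.

Let $q$ be the spectral projection of $uu^*$ for $(4\sigma,\infty)$. Its rank is at most $t/(4\sigma)$, and $\|qu\|_\HS^2=t$. Using $\|W_Q^\sigma\|_\op\le\sigma$, we obtain
\[
t=\tr(qY_QO^*)+\tr\big(qu(u-Ov)^*\big)\le\frac t4+\beta\Big(\frac t{4\sigma}\Big)^{1/2}+(t\gamma)^{1/2}.
\]
Thus $\sigma t\lesssim\beta^2+\sigma\gamma$, and \eqref{E:near} yields $\sigma\E_Qt\lesssim\epsilon$. The same holds for $v$.

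\emph{Step 4: Truncation.}
The squares $I\times I''$ arising from the cubes of the piece form a full tree of dyadic squares. On each of its leaves $I\times I''$, and for each $y$ and $\omega$, let $\tilde u$ be the projection of $u$ onto the eigenspaces of $G_I(u)$ with eigenvalues at most $4\sigma$. Put $\hat u:=u-\tilde u$. Define $\tilde v$ and $\hat v$ in the same way from the squares $I'\times I''$.

Each leaf arises from a cube of the piece, so Step 3 applies to it. Averaging over leaves, we find that $(\tilde u,\tilde v)$ is $\sigma$-stable and that
\[
\|\hat u\|_{2,Q}^2+\|\hat v\|_{2,Q}^2\lesssim\epsilon/\sigma
\]
for all $Q$ in the piece. It follows that $\|\hat u\cdot\tilde v\|_{2,Q}^2\le4\sigma\|\hat u\|_{2,Q}^2\lesssim\epsilon$, and likewise for $\tilde u\cdot\hat v$.

The remaining product $\hat Y:=\hat u\cdot\hat v$ satisfies $\E_Q\|\hat Y_Q\|_\tr\lesssim\epsilon/\sigma$. It also differs from $W_Q^\sigma-\tilde u\cdot\tilde v\in\mathcal C_Q^{5\sigma}$ by a function of norm $O(\sqrt\epsilon)$. Pairing $\hat Y$ with these two summands gives
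\[
\|\hat Y\|_{2,Q}^2\lesssim\epsilon+\sqrt\epsilon\,\|\hat Y\|_{2,Q}.
\]
Hence $\|W^\sigma-\tilde u\cdot\tilde v\|_{2,Q}\lesssim\sqrt\epsilon$. We take $(u_\sigma,v_\sigma):=(\tilde u,\tilde v)$. By \eqref{E:frozen}, the total error is $O(L\sqrt\epsilon)=O(\theta)$.
\end{proof}

\section{The bilinear case}\label{S:bilinear}

We call $(F_1,F_2,F_3)$ a \emph{bilinear triple of height $h$} if $|F_3|\le1$, $F_3$ does not depend on $x_0$, and for $i=1,2$ we have $|F_i|\le h$ and $\|F_i\|_{2,Q}\le1$ on $\T$. All three functions may depend on $\omega$. What matters in the next proposition is the logarithmic dependence on the height.

\begin{proposition}\label{P:bilinear}
Let $h\ge2$ and $0<\theta\le1$. For every bilinear triple of height $h$ there are an $O((\theta^{-1}\log h)^C)$-splitting of $\T$ and a family $Z$, constant on it, such that $[A-Z]\lesssim\theta|R_0|$.
\end{proposition}

\begin{proof}
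We regard $F_1$ and $F_2$ as matrices, with $(s,w,y)=(x_0,x_2,x_3)$ and $(s,w,y)=(x_0,x_1,x_3)$, respectively. Fix $\ell_*$ and consider only trees with $\ell(R_0)\le\ell_*$.

For $0<\sigma\le1$, let $\Phi(\sigma)$ be the supremum of $[A]/|R_0|$ over these trees and over bilinear triples of height $\sigma^{-4}$ in which one of $F_1,F_2$ belongs to $\mathcal C_Q^\sigma$ on $\T$. For fixed $x_3$ and $\omega$, the average of $F_1F_2$ over $x_0$ is the kernel of a product of two operators. Such a triple therefore satisfies
\begin{equation}\label{E:single2}
\|A_R\|_{\ell^1}\le\sigma|R| .
\end{equation}
By \eqref{E:basic}, \eqref{E:section} and \eqref{E:holder}, we have $\Phi(\sigma)\lesssim\min(1,\sigma\log(2\ell_*))$.

\emph{Step 1.}
Let $\tau\le\min(\theta,h^{-1},2^{-9})$ and $L=\log(1/\tau)$. We claim that every bilinear triple of height $h$ admits a $K$-splitting and a family $Z$, constant on it, such that
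\begin{equation}\label{E:first}
K\lesssim(L/\theta)^{C_1},\qquad[A-Z]\lesssim\big(\theta+K\Phi(4\tau)\big)|R_0| ,
\end{equation}
where $C_1\ge1$ is absolute.

Apply Lemma~\ref{L:stable} to $F_1$ and then to $F_2$. On each piece we get $F_i=Y_i+U_i+E_i$, where $Y_i$ is the sum of the stable products. Write
\[
F_1F_2=U_1F_2+(F_1-U_1)U_2+(Y_1+E_1)(Y_2+E_2).
\]
The first two terms contribute $O(K\Phi(4\tau)|R_0|)$. Since $\|Y_i\|_{2,Q}\lesssim1$, the terms containing $E_1$ or $E_2$ contribute $O(\theta|R_0|)$, by \eqref{E:holder} and \eqref{E:section}.

Consider one of the $O(L^2)$ pairs formed by a $\sigma$-stable product $u\cdot v$ from $Y_1$ and a $\sigma'$-stable product $u'\cdot v'$ from $Y_2$. Both $u$ and $u'$ are functions of $(x_0,x_3,\omega)$. Put $\Theta_I:=|I|^{-1}\sum_{x_0\in I}u'u^{\mathsf T}$, so that on $R^0$
\[
A_R(u\cdot v,u'\cdot v',F_3)=\E_\omega F_3\,(\Theta_{I_0}v)\cdot v' .
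\]
Expanding the square and using the Cauchy--Schwarz inequality, we get $\|\Theta_I\|_\HS^2\le\|G_I(u)\|_\HS\|G_I(u')\|_\HS$. Hence $\E_Q\|\Theta_I\|_\HS^2\lesssim1$ by \eqref{E:stable}, for each cube $Q$ in the full tree of first faces of the piece. Here $I$ is the $x_0$-side of $Q$.

Let $J$ be the $x_0$-side of $Q'\subset Q$. By orthogonality of martingale differences,
\[
\mathcal E(Q):=-\sum\E_Q\|\Theta_I\|_\HS^2,\qquad d(Q,Q'):=\sum\E_{Q'}\|\Theta_J-\Theta_I\|_\HS^2
\]
satisfy \eqref{E:drop}, where the sums run over all pairs of products. Split once more by Lemma~\ref{L:stop}, with $\kappa=\theta^2L^{-4}$. On each new piece, define $Z$ by replacing $\Theta_{I_0}$ with its value at the top and summing over the pairs.

Let $\Delta(x_3,\omega)$ be the difference of the two values of $\Theta$, and suppose that $\sigma\le\sigma'$. On a plane $\{\Lambda=n\}$, the maps $z\mapsto(x_2,x_3)$ and $z\mapsto(x_1,x_3)$ are injective. Therefore
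\[
\sum_{z\in R^0,\ \Lambda(z)=n}\E_\omega|(\Delta v)\cdot v'|\le\ell(R)^2\|\Delta v\|_{2,R^1}\|v'\|_{2,R^2}\lesssim\ell(R)^2(\sigma\kappa)^{1/2}(\sigma')^{-1/2}.
\]
The right-hand side is at most $\ell(R)^2\theta L^{-2}$. The case $\sigma>\sigma'$ is symmetric. Summing over the pairs and using \eqref{E:section}, we obtain \eqref{E:first}.

\emph{Step 2.}
Put $c=1/(2C_1+2)$ and $b=2C_1+4$. For small $\sigma$, apply \eqref{E:first} to a triple from the definition of $\Phi(\sigma)$, with $\theta=\sigma^c$ and $4\tau=\sigma^b$. Then $K\lesssim\sigma^{-2C_1c}$. Lemma~\ref{L:clock}, with $\F=\T$ and $\epsilon=\theta$, and \eqref{E:single2} give
\[
\Phi(\sigma)\lesssim K\theta^{-1}\sigma+\theta+K\Phi(\sigma^b)\lesssim\sigma^c+\sigma^{-2C_1c}\Phi(\sigma^b).
\]
The quantity $\Gamma:=\sup_\sigma\sigma^{-c}\Phi(\sigma)$ is finite, and we have shown that $\sigma^{-c}\Phi(\sigma)\lesssim1+\sigma^{3c}\Gamma$ for small $\sigma$. Since also $\Phi\lesssim1$, it follows that $\Gamma\lesssim1$, uniformly in $\ell_*$.

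To finish, use \eqref{E:first} with $\tau=2^{-9}(\theta/h)^{C_2}$. If $C_2$ is a large absolute constant, then $K\Phi(4\tau)\lesssim\theta$, while $L\lesssim\theta^{-1}\log h$.
\end{proof}

\begin{corollary}\label{C:structured}
Let $|F_1|,|F_2|\le1$, and let $S$ be a function on face $3$ that is $\mu$-structured for $\D_P$ on $\T$. For $0<\theta\le1$ there are an $O((\theta^{-1}\log2P)^{C})$-splitting of $\T$ and a family $Z$, constant on it, such that
\[
[A(F_1,F_2,S)-Z]\lesssim\mu^{-1}\theta|R_0| .
\]
The same holds with the indices $1,2,3$ permuted.
\end{corollary}

\begin{proof}
Write $S=\sum c_kg_ku_kv_k$. We may assume $\bar c:=\sum c_k>0$, and we have $\bar c\le2P/\mu$. Let $\omega=k$ with probability $c_k/\bar c$, and put
\[
g:=g_\omega,\qquad u:=(\bar c\mu/2)^{1/2}u_\omega,\qquad v:=(\bar c\mu/2)^{1/2}v_\omega .
\]
Then $A(F_1,F_2,S)=2\mu^{-1}A(F_1v,F_2u,g)$, and $(F_1v,F_2u,g)$ is a bilinear triple of height $2P$.
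\end{proof}

\section{Proof of Theorem~\ref{T:max}}\label{S:max}

In Subsections~\ref{SS:stable} and~\ref{SS:gain}, functions on faces $1$ and $2$ are regarded as matrices in $(s,w)=(x_0,x_3)$. The remaining variable is $y=x_2$ on face $1$ and $y=x_1$ on face $2$.

\subsection{A gain for stable products}\label{SS:stable}

\begin{lemma}\label{L:gain}
Let $(u,v)$ on face $1$ be $\sigma$-stable on $\T$, and let $(u',v')$ on face $2$ be $\sigma'$-stable on $\T$. Assume that both have size at most $D$, where $D\ge2$. Suppose that $|F_3|\le1$, that $F_3$ does not depend on $\omega$, and that it is $\eta$-uniform for $\D_P$ on $\T$, with $P\ge D^4$. Then
\[
[A(u\cdot v,u'\cdot v',F_3)]\lesssim\eta^{1/2}(\log D)\,|R_0| .
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $\sigma\le\sigma'$. On each leaf $Q=I\times I_1\times I_2$ of $\T^3$, let $\Psi$ be the average over $x_0\in I$ of the matrix $F_3\,u'u^{\mathsf T}$. Denote by $\Psi_J$ the mean of $\Psi$ over $x_0\in J$. Then on $R^0$
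\[
A_R=\E_\omega(\Psi_{I_0}v)\cdot v' .
\]

We first estimate $\Psi$ on a leaf $Q$. Let $s,s'$ run over $I$, and put $\rho:=u(s,x_2)\cdot u(s',x_2)$ and $\rho':=u'(s,x_1)\cdot u'(s',x_1)$. Then $\E_Q\|\Psi\|_\HS^2$ is the average of
\[
F_3(s,x_1,x_2)\,F_3(s',x_1,x_2)\,\rho\,\rho'
\]
over all the variables. For fixed $s'$ and $\omega$, the last three factors form $D^4$ times a test function from $\D_P$. Since $F_3$ is $8\eta$-uniform on $Q$, \eqref{E:stable} gives
\begin{equation}\label{E:expand}
\E_Q\|\Psi\|_\HS^2\le8\eta\,\E_Q\big(\|G_I(u)\|_\HS^2+\|G_I(u')\|_\HS^2+D^4P^{-1}\big)\lesssim\eta .
\end{equation}

Now fix $x_1,x_2$ and $\omega$. For each $x_3$, choose a box $R\in\T$ with $z\in R^0$ that maximizes $|\Psi_{I_0}v|$. Let $B_I$ be the sum of $vv^{\mathsf T}$ over those $x_3$ whose chosen box has $I_0=I$.

Let $J$ be a dyadic subinterval of the $x_0$-side of $R_0$. Every chosen box with $I_0\subset J$ has an ancestor in $\T$ whose $x_0$-side is $J$. There are only $O(1)$ such ancestors, since $x_1$ and $x_2$ are fixed. The Gram bound for $v$ on their $x_3$-sides gives $\sum_{I\subset J}B_I\le O(\sigma)|J|\,\mathrm{Id}$. Applying Lemma~\ref{L:carleson} to each row of $\Psi$, we obtain
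\[
\sum_{x_3}\ \max_{R:\,z\in R^0}|\Psi_{I_0}v|^2\lesssim\sigma(\log D)^2\sum_{x_0}\|\Psi\|_\HS^2 .
\]
Sum over $x_1,x_2$, average over $\omega$, and use \eqref{E:expand}. The Cauchy--Schwarz inequality and $\|v'\|_{2,R_0^2}^2\lesssim1/\sigma'$ then yield
\[
\big\|\sup_R|A_R|\big\|_{\ell^1}\lesssim(\sigma\eta/\sigma')^{1/2}(\log D)\,|R_0| .
\]
The lemma follows from \eqref{E:basic}.
\end{proof}

\subsection{A gain for bounded functions}\label{SS:gain}
The letter $g$ now denotes a function of $(x_0,x_3)$ with $|g|\le1$. Multiplying $F_1$ by $g$ has the same effect on $A$ as multiplying $F_2$ by $g$. A matrix of large rank may thus contribute as much as one of small rank, and Lemma~\ref{L:gain} cannot be applied directly. We remove these modulations by an induction in which $F_1$ and $F_2$ take turns. From here on, the given functions $F_1,F_2,F_3$ do not depend on $\omega$.

\begin{proposition}\label{P:gain}
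For each $B\ge1$ there are $c,B'>0$, depending only on $B$, with the following property. Let $0<\eta<1$ and $P=\eta^{-B'}$. If $|F_1|,|F_2|,|F_3|\le1$ and $F_3$ is $\eta$-uniform for $\D_P$ on $\T$, then
\[
[A\one_\F]\lesssim\eta^c|R_0|+\eta^B|\F|\quad\text{for every }\F\subset\T .
\]
\end{proposition}

\begin{proof}
By \eqref{E:section} and \eqref{E:holder}, we may assume that $\eta$ is small. We say that a function $F$ on face $1$ or $2$ is \emph{$(\mu,\sigma)$-flat} on $Q$ if
\[
\|\Sigma_Q^\sigma(gF)\|_{2,Q}\le\mu\quad\text{for all }g .
\]
Let $\mathfrak G_\sigma$ be the dictionary of pairs $(gV,V^2+1)$, where $|V|\le\sigma^{-2}$ and the matrix $V$ has rank at most $\sigma^{-2}$ for each $y$.

If $|F|\le1$, $\sigma\le\mu\le1$, and $F$ is $\frac\mu2$-uniform for $\mathfrak G_\sigma$ on $Q$, then $F$ is $(\mu,\sigma)$-flat on $Q$. Indeed, suppose that $Y=\Sigma_Q^\sigma(gF)$ has $\|Y\|_{2,Q}>\mu$. By (F3), the function $V=Y/\|Y\|_{2,Q}$, extended by zero, is allowed in $\mathfrak G_\sigma$. But $\E_QFgV\ge\|Y\|_{2,Q}>\frac\mu2\E_Q(V^2+1)$.

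Let $C_3\ge1$ be such that two successive applications of Lemma~\ref{L:stable} produce an $O((L/\theta)^{C_3})$-splitting, where $L$ is the larger of the two logarithms. Put
\[
a:=\frac1{4C_3+4},\qquad n_0:=\Big\lceil\frac{B+1}a\Big\rceil,\qquad\mu_n:=\eta^{an},\qquad\sigma_n:=\mu_{n_0}^{4^{n_0-n}} .
\]
We show by downward induction on $n=n_0,\dots,0$ that, for some $c_n>0$ and all trees,
\begin{equation}\label{E:induction}
[A\one_\F]\lesssim\eta^{c_n}|R_0|+\eta^{B+n/n_0}|\F|
\end{equation}
under the additional assumption that one of $F_1,F_2$ is $(\mu_n,\sigma_n)$-flat on $\T$. For $n=0$ this assumption is vacuous, so the proposition will follow. By symmetry, let $F_2$ be the flat function.

To estimate $\|A_R\|_{\ell^1}$, we pair $A_R$ with a function $F_0(z)$ bounded by $1$. For fixed $x_1$ and $x_2$, the factors $F_3$ and $F_0$ are functions of $x_0$ and of $x_3$, respectively. Hence
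\begin{equation}\label{E:trop}
\|A_R(V,V',F_3)\|_{\ell^1}\le|R|\,\E\big(\|V_{R^1}\|_\tr\|V'_{R^2}\|_\op\big)
\end{equation}
for any $V$ and $V'$, where $\E$ averages over $x_1,x_2$ and $\omega$. The same holds with the two norms interchanged. Similarly, fixing $x_2$ and taking $g=F_1$, we get
\[
\|A_R\|_{\ell^1}\le|R|\sup_g\E_{R^2}\|(gF_2)_{R^2}\|_\op\le(\sigma_n+\mu_n)|R| .
\]
This proves \eqref{E:induction} for $n=n_0$, with $c_{n_0}=1$.

Now let $n<n_0$. Put $c_n:=\min(c_{n+1}/4,\,1/n_0,\,a/6)$ and $\theta:=\eta^{c_n}$. Apply Lemma~\ref{L:regular} to $F_1$, with the dictionary $\mathfrak G_{\sigma_{n+1}}$ and level $\mu_{n+1}/2$, to write $F_1=S+U+E$ on each piece.

The functions $E$ contribute $O(\theta|R_0|)$ in total, by \eqref{E:holder} and \eqref{E:section}. Each $\theta U$ is bounded by $1$ and is $(\mu_{n+1},\sigma_{n+1})$-flat on its piece. By the induction hypothesis, the functions $U$ contribute at most a constant times
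\[
\theta^{-1}\big(\theta^{-2}\eta^{c_{n+1}}|R_0|+\eta^{B+(n+1)/n_0}|\F|\big)\le\theta|R_0|+\eta^{B+n/n_0}|\F| .
\]
The tops have total measure $O(\theta^{-2}|R_0|)$, and $\theta^{-2}\eta^{a/2}\le\theta$. It therefore suffices to prove that, for a piece $\T'$ with top $R'$,
\begin{equation}\label{E:tree}
[A(S,F_2,F_3)\one_{\F\cap\T'}]\lesssim\eta^{a/2}|R'|+\eta^{B+1}|\F\cap\T'| .
\end{equation}

We have $S=\sum c_kg_kV_k$ with $\E_Q\sum c_k(V_k^2+1)\le4/\mu_{n+1}$. Let $(g,V)=(g_k,V_k)$ with probability $c_k\mu_{n+1}/4$, and $(g,V)=(0,0)$ with the remaining probability. With $V':=gF_2/\mu_n$,
\[
A(S,F_2,F_3)=4\eta^{-a}A(V,V',F_3).
\]
Put $\tau:=\sigma_n/\mu_n$, so that $\sigma_n\le\tau\le\sigma_{n+1}^3$. On $\T'$ we have
\[
\|V\|_{2,Q}\le1,\quad\E_Q\|V_Q\|_\tr\le\sigma_{n+1}^{-1},\quad|V|\le\tau^{-2},\quad\|\Sigma_Q^\tau V'\|_{2,Q}\le1,\quad|V'|\le\tau^{-1}.
\]

Apply Lemma~\ref{L:stable} with precision $\eta^{2a}$, first to $V'$ with threshold $\tau$ and then to $V$ with threshold $\tau^2$. Let $L=\log(1/\eta)$. We obtain an $O(L^{C_3}\eta^{-2aC_3})$-splitting of $\T'$. On its pieces $V=Y_1+U_1+E_1$ and $V'=Y_2+U_2+E_2$, where $Y_1$ and $Y_2$ are sums of $O(L)$ stable products. By \eqref{E:stable}, $\|Y_2\|_{2,Q}\lesssim L$ and $\E_Q\|(Y_2)_Q\|_\tr\lesssim\tau^{-1}$. We write
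\[
VV'=Y_1Y_2+(VE_2+E_1Y_2)+(VU_2+U_1Y_2)
\]
and estimate the three groups in reverse order.

By \eqref{E:trop}, the third group contributes $O(\tau\sigma_{n+1}^{-1}|\F\cap\T'|)$, and $\eta^{-a}\tau\sigma_{n+1}^{-1}\le\sigma_{n+1}\le\eta^{B+1}$. By \eqref{E:holder} and \eqref{E:section}, the second group contributes $O(L\eta^{2a}|R'|)$.

The stable pairs have size at most $D=\sigma_0^{-2C}$, which is a fixed power of $1/\eta$. Choose $B'$ so that $P\ge D^4$. By Lemma~\ref{L:gain}, the first group contributes at most a constant times
\[
L^{C_3+3}\eta^{1/2-2aC_3}|R'|=L^{C_3+3}\eta^{2a}|R'| .
\]
Multiplying these bounds by $4\eta^{-a}$ gives \eqref{E:tree}.
\end{proof}

\subsection{Reducing the number of scales}
The next statement is the dyadic form of Theorem~\ref{T:max}.

\begin{proposition}\label{P:main}
There is an absolute constant $c>0$ such that the following holds for $0<\lambda<1$. If $|F_1|,|F_2|,|F_3|\le1$ and $F_1$ is $\lambda$-uniform for $\D_1$ on $\T$, then $[A]\lesssim\lambda^c|R_0|$.
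\end{proposition}

\begin{proof}
Pair $A_R$ with a function $F_0(z)$ bounded by $1$, and fix $x_1$. The product $F_0F_2F_3$ is then a test function from $\D_1$. Hence
\begin{equation}\label{E:single3}
\|A_R\|_{\ell^1}\le3\lambda|R| .
\end{equation}
Let $C_4\ge1$ be the exponent in Corollary~\ref{C:structured}.

\emph{Step 1: Polynomially many boxes.}
We show that for every $B\ge1$ there is $c(B)>0$ such that
\begin{equation}\label{E:finite}
[A\one_\F]\lesssim\lambda^{c(B)}|R_0|\quad\text{whenever }|\F|\lesssim\lambda^{-B}|R_0| .
\end{equation}
Put $\eta:=\lambda^{1/(8C_4+12)}$, and define $B_1$ by $\eta^{B_1}=\lambda^{B+1}$. Let $c_1\le1$ and $P$ be given by Proposition~\ref{P:gain} for the parameter $B_1$, and put $\theta:=\eta^{c_1/4}$.

Apply Lemma~\ref{L:regular} to $F_3$, with the dictionary $\D_P$ and level $\eta$, to write $F_3=S+U+E$. On each piece apply Corollary~\ref{C:structured} to $S$, with precision $\eta^2$. Since $\log2P\lesssim\eta^{-1/C_4}$, we obtain a $K$-splitting with
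\[
K\lesssim\theta^{-2}(\eta^{-2}\log2P)^{C_4}\lesssim\eta^{-2C_4-3}=\lambda^{-1/4},
\]
and a family $Z$ that is constant on it. Lemma~\ref{L:clock}, with $\epsilon=\lambda^{1/4}$, provides a set $\F'$ with $|\F'|\lesssim\lambda^{-1/2}|R_0|$. By \eqref{E:single3}, $[A\one_{\F'}]\lesssim\lambda^{1/2}|R_0|$.

Next we estimate $A-Z$. We use Corollary~\ref{C:structured} for $S$, \eqref{E:section} for $E$, and Proposition~\ref{P:gain} for $\theta U$. This gives
\[
[(A-Z)\one_{\F\cup\F'}]\lesssim\big(\theta^{-2}\eta+\theta+\theta^{-3}\eta^{c_1}+\theta^{-1}\lambda\big)|R_0|\lesssim\theta|R_0| .
\]
Now \eqref{E:finite} follows from Lemma~\ref{L:clock}.

\emph{Step 2: All boxes.}
Fix $\ell_*$, and let $\Phi(\lambda)$ be the supremum of $[A]/|R_0|$ under the hypotheses of the proposition, over trees with $\ell(R_0)\le\ell_*$. By \eqref{E:section} and \eqref{E:single3}, we have $\Phi(\lambda)\lesssim\min(1,\lambda\log(2\ell_*))$.

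Let $B:=6C_4+2$, $c:=\min(c(B),\frac14)$ and $\theta:=\lambda^c$. Apply Lemma~\ref{L:regular} to $F_1$, with the dictionary $\D_1$ and level $\lambda^5$, to write $F_1=S+U+E$. On each piece apply Corollary~\ref{C:structured} to $S$, with precision $\lambda^6$. We get an $O(\lambda^{-6C_4-1})$-splitting and a family $Z$, constant on it. Each $\theta U$ is bounded by $1$ and is $\lambda^5$-uniform on its piece, so
\[
[A-Z]\lesssim\big(\theta^{-2}\lambda+\theta+\theta^{-3}\Phi(\lambda^5)\big)|R_0| .
\]
Use Lemma~\ref{L:clock} with $\F=\T$ and $\epsilon=\lambda$. The resulting set $\F'$ has $|\F'|\lesssim\lambda^{-B}|R_0|$, so \eqref{E:finite} applies to it. Thus
\[
\Phi(\lambda)\lesssim\lambda^c+\lambda^{-3c}\Phi(\lambda^5).
\]
The finite quantity $\Gamma:=\sup_\lambda\lambda^{-c}\Phi(\lambda)$ therefore satisfies $\lambda^{-c}\Phi(\lambda)\lesssim1+\lambda^c\Gamma$. Using this for small $\lambda$, and $\Phi\lesssim1$ otherwise, we conclude that $\Gamma\lesssim1$, uniformly in $\ell_*$.
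\end{proof}

\subsection{Transference}
We now prove Theorem~\ref{T:max}. By symmetry it suffices to obtain the bound with $\|f_1\|_{[H]}$. For $\xi\in X$, define
\[
F_i:=f_i\big(T^{\Lambda(z)-\alpha_i(x_0+x_1+x_2+x_3)}\xi\big),\qquad i=1,2,3 .
\]
This function does not depend on $x_i$. Moreover, $\A_N(f_1,f_2,f_3)(T^{\Lambda(z)}\xi)$ is the average of $F_1F_2F_3$ over the $N$ integers $x_0$ with $-N\le x_0+x_1+x_2+x_3\le-1$.

Given $N\ge mH$, let $\ell\ge H$ be the power of two with $m\ell/2<N\le m\ell$. All but at most $2\ell$ of those $N$ integers are covered by dyadic intervals of length $\ell$ contained among them. The corresponding boxes satisfy \eqref{E:admissible}. Hence
\begin{equation}\label{E:cover}
|\A_N(f_1,f_2,f_3)(T^{\Lambda(z)}\xi)|\le\frac4m+\sum_{\ell(R)=\ell}|A_R(z)| .
\end{equation}

The exponent of $T$ in $F_1$ is $\beta_0x_0+\beta_2x_2+\beta_3x_3$, where the $\beta_k$ are nonzero integers because the $\alpha_i$ are distinct and nonzero. Put $b:=\max|\beta_k|$, and let $\ell_1\le H$ be the largest power of two with $b(\ell_1-1)<H$. Fix a cube $Q_0$ of large side $\ell_0$. The boxes with $R^0\subset Q_0$ and $\ell(R)\ge\ell_1$ form $O(1)$ trees, whose tops have the face $Q_0$.

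The left-hand side of \eqref{E:cover} depends on $z$ only through $\Lambda(z)$. So the best $N$ can be chosen as a function of $\Lambda(z)$, and summing over $z$ gives
\begin{equation}\label{E:transfer}
\sum_{z\in Q_0}\ \sup_{mH\le N\le m\ell_0}|\A_N(f_1,f_2,f_3)(T^{\Lambda(z)}\xi)|\le\frac4m|Q_0|+\sum_{\text{trees}}[A].
\end{equation}

For a cube $Q$ on face $1$, let $\varrho(Q)$ be the supremum of $|\E_QF_1\phi|$ over the test functions of $\D_1$. Let $\bar\varrho$ be the function equal to $\varrho(Q)$ on each cube $Q$ of side $\ell_1$. Then $\varrho(Q)\le\E_Q\bar\varrho$ for all cubes of side at least $\ell_1$.

On a cube of side $\ell_1$, each $\beta_kx_k$ ranges over a subset of density at least $1/(2b)$ of an interval of $H$ integers. Extend the three factors of $\phi$ by zero to the products of these intervals. Three applications of the Cauchy--Schwarz inequality, followed by Jensen's inequality and the invariance of $\nu$, give
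\begin{equation}\label{E:gowers}
\int_X\bar\varrho\,d\nu\le(2b)^3\|f_1\|_{[H]} .
\end{equation}

Let $0<\lambda<1$, and consider one of the trees. The first faces of its maximal boxes with $\E_{R^1}\bar\varrho>\lambda$ are pairwise equal or disjoint. These boxes thus have total measure $O(\lambda^{-1}|R_0|\,\E_{R_0^1}\bar\varrho)$. We apply \eqref{E:section} to the trees below them. The remaining boxes, if any, form a tree on which $F_1$ is $\lambda$-uniform for $\D_1$. By Proposition~\ref{P:main},
\[
[A]\lesssim\big(\lambda^c+\lambda^{-1}\E_{R_0^1}\bar\varrho\big)|Q_0| .
\]
Insert this in \eqref{E:transfer}, integrate over $\xi$, and use \eqref{E:gowers}. Dividing by $|Q_0|$ and letting $\ell_0\to\infty$, we obtain
\[
\int_X\sup_{N\ge mH}|\A_N(f_1,f_2,f_3)|\,d\nu\le\frac4m+O\big(\lambda^c+\lambda^{-1}\|f_1\|_{[H]}\big).
\]
Letting $\lambda$ tend to $\|f_1\|_{[H]}^{1/2}$ completes the proof. \qed

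\section{Proof of Theorem~\ref{T:ae}}\label{S:ae}

Let $M_i$ be the ergodic maximal operator of $T^{\alpha_i}$. By H\"older's inequality,
\begin{equation}\label{E:HL}
\sup_N|\A_N(f_1,f_2,f_3)|\le\prod_{i=1}^3\big(M_i|f_i|^{p_i}\big)^{1/p_i},
\end{equation}
where the $i$-th factor is $\|f_i\|_\infty$ if $p_i=\infty$. By the maximal ergodic theorem, the set of triples for which the averages converge almost everywhere is therefore closed in $L^{p_1}\times L^{p_2}\times L^{p_3}$. It suffices to treat bounded real functions.

Passing to the factor generated by the three functions, we may assume that $X$ is standard. By the ergodic decomposition, we may also assume that $T$ is ergodic. Let $\mathcal Z_2$ be the factor from Lemma~\ref{L:HK}, and write $f_i=\E(f_i|\mathcal Z_2)+f_i^\perp$. By multilinearity and normalization, there are two cases to consider, in both of which $|f_1|,|f_2|,|f_3|\le1$.

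Suppose first that $\E(f_i|\mathcal Z_2)=0$ for some $i$. Then $\|f_i\|_{[H]}\to0$ as $H\to\infty$, and Theorem~\ref{T:max} gives
\[
\int_X\limsup_{N\to\infty}|\A_N(f_1,f_2,f_3)|\,d\nu\le\frac4m
\]
for every $m\ge2$. Hence the averages tend to zero almost everywhere.

Suppose next that all three functions are $\mathcal Z_2$-measurable. They are then limits in $L^3$ of functions lifted from continuous functions on a common nilsystem factor. The averages of the latter converge by Lemma~\ref{L:HK}. Almost everywhere convergence passes to the limit by \eqref{E:HL} with $p_1=p_2=p_3=3$. \qed

\end{document}
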